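\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\wH}{\widehat{H}}
\newcommand{\wG}{\widehat{G}}
\newcommand{\bH}{\overline{H}}
\newcommand{\lra}{\longrightarrow}

\title{On the mapping class groups of $\#_r(S^k \times S^k)$ for $k$ even}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For even $k \geq 4$ we calculate the mapping class group and the group of homotopy equivalences of $\#_r(S^k \times S^k)$ in terms of homotopy spheres, homotopy groups of spheres and the real Clifford group. More generally, we solve the extension problems of Kreck and Baues for all $(k-1)$-connected almost-parallelisable $2k$-manifolds with $k$ even. For $k \neq 6$ their extensions of $O_{r,r}(\Z)$ by finite abelian groups split if and only if $r \leq 2$. We also show that $\pi_0\Diff(S^7 \times S^7) \to SL_2(\Z)$ does not split.
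\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed smooth oriented $(k-1)$-connected almost-parallelisable $2k$-manifold with $k \geq 3$ and $H := H_k(M) \neq 0$, and $\phi$ is its intersection form. The basic examples are
\[ M_r = M_r^{2k} := \#_r(S^k \times S^k). \]
Diffeomorphisms and homotopy equivalences are assumed to preserve orientation. We study the group $\cE(M)$ of homotopy classes of self-equivalences, the mapping class group $\pi_0\Diff(M)$, and its variant $\Gamma(M) := \pi_0\Diff(M, D^{2k})$ in which a disc is kept fixed. The last two groups agree for $M = M_r$.

Diffeomorphisms supported in a disc give a central extension
\begin{equation} \label{centext}
0 \lra \Theta_{2k+1} \lra \Gamma(M) \lra \Aut(M) \lra 1,
\end{equation}
where $\Aut(M) := \pi_0\Diff(M)/\Theta_{2k+1}$. Let $G$ be the group of automorphisms of $H$ preserving Wall's extended quadratic form \cite{Wa}. Let $S_k \subset \pi_k(SO_{k+1})$ and $A_k \subset \pi_{2k+1}(S^{k+1})$ be the images of $\pi_k(SO_k)$ and $\pi_{2k}(S^k)$. Kreck \cite{Kre} and Baues \cite{B} established a map of extensions
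\begin{equation} \label{ext}
\begin{array}{ccccccccc}
0 & \lra & H \otimes S_k & \lra & \Aut(M) & \lra & G & \lra & 1 \\[2pt]
 & & \big\downarrow {\scriptstyle {\rm Id} \otimes J} & & \big\downarrow & & \big\Vert & & \\[2pt]
0 & \lra & H \otimes A_k & \lra & \cE(M) & \lra & G & \lra & 1.
\end{array}
\end{equation}

Crowley \cite{Cr} identified the extensions $(\ref{ext})$ for $M_r$ when $k = 3, 7$ and proved that they split only for $r = 1$. Krannich \cite{Kra} then determined both $(\ref{centext})$ and $(\ref{ext})$ for $M_r$ and every odd $k$, extending earlier work in \cite{B, F, Kry1, Kry2, GRW}. For even $k$ he computed the abelianisation of $\Gamma(M_r)$, but left both extension problems open and noted that they need new arguments. The special case $k = 6$, where $S_k = 0$, is treated in \cite{GRW}, and $\cE(S^k \times S^k)$ is computed in \cite{B}. We solve both problems for every even $k$ and every $M$. Our first result answers the splitting question.

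\begin{Theorem} \label{splitthm}
If $k$ is even, assume that $\phi$ is indefinite. Both extensions in $(\ref{ext})$ split except in the following cases, where neither does:
\begin{enumerate}
\item[\em{(i)}] $k = 3$ or $7$ and ${\rm rank}\, H \geq 4$;
\item[\em{(ii)}] $k$ is even, $k \neq 6$ and ${\rm rank}\, H \geq 6$.
\end{enumerate}
In particular, for even $k \neq 6$ the extensions for $M_r$ split if and only if $r \leq 2$.
\end{Theorem}

The new content is the case of even $k$, where we can describe the groups themselves. In this case $\phi$ is even and $G = O(H)$. Let $\wH$ be the central extension of $H$ by $\{\pm 1\}$ with commutator $(-1)^{\phi}$, and let $\wG$ be the group of automorphisms of $\wH$ which cover elements of $G$. It is an extension of $G$ by $H \otimes \Z/2$. The real Clifford group gives a central extension $\Cl(H)$ of $\wG$ by $\{\pm 1\}$: see Definition \ref{cldef}.

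Let $\tau \in S_k$ be the class of the tangent bundle of $S^{k+1}$ and let $w \in A_k$ be the Whitehead square of $S^{k+1}$. The group $S_k$ is a vector space over $\Z/2$ with a canonical basis $\cB$ whose sum is $\tau$:
\[ \cB = \left\{ \begin{array}{ll}
\emptyset & \text{if } k = 6, \\
\{\tau\} & \text{if } k \equiv 2, 4, 6 \!\!\pmod 8,\ k \neq 6, \\
\text{the two stably non-trivial classes} & \text{if } k \equiv 0 \!\!\pmod 8.
\end{array} \right. \]
For $\beta \in S_k$ let $\Sigma_\beta \in \Theta_{2k+1}$ be the boundary of the plumbing of two copies of the disc bundle over $S^{k+1}$ defined by $\beta$. Thus $\Sigma_\tau$ is the Kervaire sphere. For a group $X$ mapping onto $G$, let $X^{\cB}$ be the fibre product over $G$ of copies of $X$ indexed by $\cB$, with $X^{\emptyset} = G$. Let $z_\beta \in \Cl(H)^{\cB}$ be the element $-1$ of the factor indexed by $\beta$. Our main result is the following.

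\begin{Theorem} \label{mainthm}
Let $k$ be even, with no assumption on the signature of $M$. There are isomorphisms of groups over $G$ as follows.
\begin{enumerate}
\item[\em{(i)}] $\Aut(M) \cong \wG^{\cB}$.
\item[\em{(ii)}] $\cE(M)$ is the push-out of $\wG$ along $H \otimes \Z/2 \to H \otimes A_k$, $v \otimes 1 \mapsto v \otimes w$.
\item[\em{(iii)}] $\Gamma(M) \cong \big(\Theta_{2k+1} \times \Cl(H)^{\cB}\big) \big/ \langle (\Sigma_\beta, z_\beta) : \beta \in \cB \rangle$, compatibly with {\em (i)} and by the identity on $\Theta_{2k+1}$.
\end{enumerate}
\end{Theorem}

For example, $\pi_0\Diff(S^4 \times S^4)$ is the product of $(\Z/2)^3$ and the dihedral group of order $16$. The solution of the Kervaire invariant problem, completed in \cite{Bro, HHR, LWX}, shows that for even $k \geq 4$ the sphere $\Sigma_\tau$ is standard exactly when $k = 6, 14, 30$ or $62$. This gives the first of two corollaries.

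\begin{Corollary} \label{centcor}
For even $k$, the extension $(\ref{centext})$ splits if and only if $k = 6, 14, 30$ or $62$.
\end{Corollary}

\begin{Corollary} \label{actcor}
In case {\em (ii)} of Theorem \ref{splitthm} there is a subgroup $(\Z/2)^4 \subset G$, generated by four reflections, whose action on $H$ is not induced by an action on $M$, even up to homotopy.
\end{Corollary}

Our last result concerns the full mapping class group in all dimensions.

\begin{Theorem} \label{diffthm}
For $k \geq 3$ and $r \geq 1$, the surjection $\pi_0\Diff(M_r^{2k}) \to G$ splits if and only if one of the following holds:
\begin{enumerate}
\item[\em{(i)}] $r = 1$ and $k \neq 3, 7$;
\item[\em{(ii)}] $k = 6$;
\item[\em{(iii)}] $r = 2$, $k$ is even and the Kervaire sphere is divisible by $2$ in $\Theta_{2k+1}$.
\end{enumerate}
\end{Theorem}

For odd $k$ this is due to Krannich \cite[Corollary C]{Kra} and, for $S^3 \times S^3$, to Fried and Krylov \cite{F, Kry2}, with one exception. The case of $S^7 \times S^7$ is recorded as open in \cite{J}, and we settle it here.

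\begin{Remark}
The divisibility in Theorem \ref{diffthm} (iii) holds for $k = 6, 14, 30, 62$. By \cite{Bro, Bru} it fails whenever $k+2$ is not a power of $2$. For $k = 2^j - 2 \geq 126$ it is a question about $\Theta_{2k+1}$ alone, which we do not answer. For definite $\phi$, Theorem \ref{mainthm} turns the splitting of $(\ref{ext})$ into a question about the lattice $H$. Lemma \ref{nonlift} answers it when $\pm E_8$ is a summand, but we make no general claim.
\end{Remark}

In the remainder of the introduction we state the results from the literature on which we rely. Section \ref{algsec} is algebraic. In Section \ref{cohsec} we find $\wH$ inside a cohomotopy group of $\Sigma M$ and identify the extensions $(\ref{ext})$. Section \ref{plumbsec} identifies $(\ref{centext})$, and Section \ref{diffsec} proves Theorem \ref{diffthm}.

\subsection{Theorems of Kreck, Baues and Milnor} \label{recall}

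Let $M^\bullet$ be the complement of the interior of the fixed disc. It is a parallelisable handlebody, homotopy equivalent to a wedge of $k$-spheres. By a \emph{framing} we mean a homotopy class of stable framings of $M^\bullet$ compatible with the orientation. The framings form a torsor under $\Hom(H, \pi_k(SO))$, on which $\Aut(M)$ acts. We use $\phi$ to identify $H$ with $H^k(M)$ and $H \otimes A$ with $\Hom(H, A)$.

Kreck \cite[Theorem 2, Proposition 3]{Kre} proved that $(\ref{centext})$ and the upper row of $(\ref{ext})$ are exact. He also showed that $\pi_0\Diff(M)$ is the quotient of $\Gamma(M)$ by a single element $\Sigma_M \in \Theta_{2k+1}$, and that $\Sigma_{M_r} = 0$; see also \cite[Lemmas 1.1 and 1.2]{Kra}. His isomorphism from the kernel of $\Aut(M) \to G$ to $\Hom(H, S_k)$ records the derivative of a diffeomorphism in the directions normal to embedded $k$-spheres. From this definition we have the following.
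\begin{itemize}
\item The isomorphism is compatible with connected sums.
\item The kernel acts on framings by translation through $\Hom(H, S_k) \to \Hom(H, \pi_k(SO))$.
\item Suppose that an embedding $S^k \times D^k \subset M^\bullet$ represents $v \in H$ and that $b \colon (D^k, \partial D^k) \to (SO_k, {\rm Id})$ represents $\beta \in S_k$. Then the Dehn twist $(x, y) \mapsto (b(y)x, y)$ represents $\pm v \otimes \beta$.
\end{itemize}

Write $M \simeq M^\bullet \cup_h D^{2k}$. The Pontrjagin--Thom construction assigns to a framing $F$ a stable homotopy class of degree one
\[ [M]_F \in \pi_{2k}^s(M^\bullet/\partial M^\bullet) = \pi_{2k}^s(M). \]
Hence $h$ is stably trivial, and so $\Sigma h \simeq 0$ by the Freudenthal theorem. In this situation Baues \cite[Theorems 8.14 and 10.3]{B} gives the lower row and the commutativity of $(\ref{ext})$; see also \cite[\S 1.1]{Cr}. The kernel of $\cE(M) \to G$ consists of the pinch maps
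\[ M \lra M \vee S^{2k} \xrightarrow{\ {\rm Id} \vee \gamma\ } M, \qquad \gamma \in \pi_{2k}(M^\bullet), \]
and these are classified by $\Sigma\gamma \in H \otimes A_k$. (The kernel of suspension is spanned by Whitehead products $[u \circ \eta, v]$. As $\phi$ is unimodular, these are absorbed by self-homotopies of the inclusion $M^\bullet \to M$.)

For even $k$ we have $S_k = \pi_k(SO_{k+1})$ and $A_k = \pi_{2k+1}(S^{k+1})$, and there are exact sequences
\begin{equation} \label{stab}
0 \to \langle \tau \rangle \to S_k \to \pi_k(SO) \to 0, \qquad 0 \to \langle w \rangle \to A_k \to \pi_k^s \to 0.
\end{equation}
Here $J\tau = w$, and $\tau$ and $w$ have order two unless $k = 6$, when both vanish.

Finally we recall Milnor's plumbing pairing \cite{Mi, La}. For $\beta, \beta' \in S_k$ let $\sigma(\beta, \beta') \in \Theta_{2k+1}$ be the boundary of the plumbing of the corresponding disc bundles over $S^{k+1}$. Let $b, b' \colon \mathbb{R}^k \to SO_k$ be compactly supported representatives of $\beta$ and $\beta'$. The commutator of
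\begin{equation} \label{milnor}
(x, y) \longmapsto (b(y)x, y) \quad \text{and} \quad (x, y) \longmapsto (x, b'(x)y)
\end{equation}
is a compactly supported diffeomorphism of $\mathbb{R}^{2k}$, and it represents $\pm\sigma(\beta, \beta')$. The pairing $\sigma$ is bilinear, and $\sigma(\beta, \beta) = \Sigma_\beta$.

\section{Lattices, $1$-cocycles and Clifford groups} \label{algsec}

In this section $(H, \phi)$ is an even unimodular lattice of rank $2r$, with $q(x) := \phi(x, x)/2$, $G := O(H)$ and $\bH := H/2H$. We write $O(\bH)$ for the orthogonal group of $q$ mod $2$, and $U$ for the hyperbolic plane.

Let $A$ be an abelian group and let $w \in A$ satisfy $2w = 0$. As $H$ is free abelian, there is a central extension $\Pi(A, w)$ of $H$ by $A$ with commutator pairing $\phi(x, y)w$, unique up to isomorphism. Let $G(A, w)$ be the group of its automorphisms which are the identity on $A$ and cover an element of $G$. By uniqueness there is an extension
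\[ 0 \lra \Hom(H, A) \lra G(A, w) \lra G \lra 1. \]
For $(A, w) = (\Z/2, 1)$ we obtain $\wH$ and $\wG$, which are familiar from lattice vertex algebras \cite[Chapters 5 and 6]{FLM}. In general $\Pi(A, w)$ and $G(A, w)$ are the push-outs of $\wH$ and $\wG$ along the maps induced by $1 \mapsto w$.

We write $\wH$ multiplicatively, and $\hat x$ denotes a lift of $x \in H$. The elements $(-1)^{q(x)}\hat x^2$ form a central subgroup preserved by $\wG$. The quotient $E$ is an extraspecial $2$-group with $E/\{\pm 1\} = \bH$, in which $\hat x^2 = (-1)^{q(x)}$. The group $\Aut(E)$ is an extension of $O(\bH)$ by the inner automorphisms $\bH$, so the five lemma gives
\[ \wG \cong \Aut(E) \times_{O(\bH)} G. \]
The Arf invariant of $q$ mod $2$ vanishes because $\det \phi = \pm 1$. Hence $E$ has a unique faithful irreducible real representation $V$, which has dimension $2^r$ and is absolutely irreducible. The normaliser $C$ of $E$ in $O(V)$ is the \emph{real Clifford group}, see \cite{NRS}. By Schur's lemma $C/\{\pm 1\} \cong \Aut(E)$.

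\begin{Definition} \label{cldef}
We set $\Cl(H) := C \times_{O(\bH)} G$. It is an extension of $G$ by $E$ and a central extension of $\wG$ by $\{\pm 1\}$.
\end{Definition}

For an orthogonal sum $H \oplus H'$ the double cover is the central product of $\wH$ and $\wH'$, and the representation is $V \otimes V'$. So the tensor product gives a homomorphism
\begin{equation} \label{tensor}
\Cl(H) \times \Cl(H') \lra \Cl(H \oplus H')
\end{equation}
which covers the evident map on automorphisms of the double covers.

Griess \cite{Gr} proved that $\Aut(E) \to O(\bH)$ splits if and only if $r \leq 2$. We need versions of this over $\Z$ and with other coefficients, and we prove them directly.

\begin{Lemma} \label{nonlift}
Suppose that $w \neq 0$ and that $H$ has an orthogonal summand $U^3$ or $\pm E_8$. Then four commuting reflections generate a subgroup $(\Z/2)^4 \subset G$ which does not lift to $G(A, w)$.
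\end{Lemma}

\begin{proof}
There are pairwise orthogonal vectors $v_1, \dots, v_4 \in H$ with $q(v_i) = \pm 1$ which are distinct mod $2H$ and whose sum is $2u$ for some $u \in H$. In $E_8$ take the roots $\varepsilon_1 \pm \varepsilon_2$ and $\varepsilon_3 \pm \varepsilon_4$. In $U^3$, with hyperbolic basis $e_i, f_i$, put $d = e_1 - f_1$, $e = e_2 + e_3$, $f = f_2 + f_3$ and take
\[ e_1 + f_1, \qquad d + e, \qquad d + f, \qquad d + e + f. \]
Let $\rho_i(x) = x - q(v_i)\phi(x, v_i)v_i$ be the reflection in $v_i$.

In $E$ the elements $\hat v_i$ commute and have square $-1$. So $(1 + \hat v_i)/\sqrt{2}$ is an orthogonal transformation of $V$ with square $\hat v_i$. It conjugates $\hat x$ to $\hat x$ if $\phi(x, v_i)$ is even and to $\hat v_i \hat x$ otherwise. It therefore lies in $C$, and together with $\rho_i$ it defines an element of $\wG$. The images $T_i$ of these elements in $G(A, w)$ commute, cover the $\rho_i$, and satisfy $T_i^2 = \phi(v_i, -)w$.

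Suppose that $R_i = a_iT_i$, with $a_i \in \Hom(H, A)$, are commuting involutions. For $j \neq 1$ the relation $R_1R_j = R_jR_1$ reads
\[ a_1 \circ (\rho_j - 1) = a_j \circ (\rho_1 - 1). \]
The vectors $v_1, v_j$ have Gram determinant $\pm 4$ and are independent mod $2$, so they span a direct summand of $H$. Hence some $x$ has $\phi(x, v_j) = 1$ and $\phi(x, v_1) = 0$. Evaluating at $x$ gives $a_1(v_j) = 0$. The relation $R_1^2 = 1$ reads
\[ a_1 + a_1 \circ \rho_1 + \phi(v_1, -)w = 0. \]
Since $\phi(v_1, u) = \pm 1$ and $u + \rho_1(u) = v_2 + v_3 + v_4$, evaluating at $u$ gives $w = 0$, a contradiction.
\end{proof}

\begin{Lemma} \label{lowrank}
\begin{enumerate}
\item[\em{(i)}] Let $H = U$, with hyperbolic basis $e, f$ and any lifts $\hat e, \hat f$. The automorphisms $\hat e \leftrightarrow \hat f$ and $(\hat e, \hat f) \mapsto (\hat e^{-1}, \hat f^{-1})$ of $\wH$ define a splitting of $\wG \to G = (\Z/2)^2$, and this splitting lifts to $\Cl(H)$.
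\item[\em{(ii)}] Let $H = U^2$. There is a splitting $\zeta \colon G \to \wG$ such that $\zeta^*\Cl(H)$ is the pull-back of $\Z/4 \to \Z/2$ along a homomorphism $\delta \colon G \to \Z/2$ which is non-trivial on a reflection.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) In $E$ the elements $\hat e$ and $\hat f$ are anticommuting involutions. The first automorphism of $E$ is conjugation by the involution $(\hat e + \hat f)/\sqrt 2 \in C$. The second automorphism is trivial on $E$, and we lift it by $1 \in C$.

(ii) Take $V$ to be the quaternions and write $(a, b)$ for the map $x \mapsto a x \bar b$. Then $E = \{(a, b) : a, b \in Q_8\}$, where $Q_8$ is the quaternion group. The quaternions
\[ \omega = (-1 + \mathbf{i} + \mathbf{j} + \mathbf{k})/2 \quad \text{and} \quad t = (\mathbf{i} - \mathbf{j})/\sqrt 2 \]
generate a group $Q \cong \Z/3 \rtimes \Z/4$ which normalises $Q_8$, and $Q/\{\pm 1\}$ maps isomorphically to ${\rm Out}(Q_8)$. Let $N \subset C$ be generated by the $(a, b)$ with $a, b \in Q$ and by $x \mapsto \bar x$, which conjugates $(a, b)$ to $(b, a)$. Then $N/\{\pm 1\}$ has order $72$ and injects into $O(\bH)$, which also has order $72$. This splits $\Aut(E) \to O(\bH)$ and so defines $\zeta$.

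Let $\nu \colon Q \to \Z/4$ be the homomorphism with $\nu(t) = 1$, so that $\nu(-1) = 2$. Sending $(a, b)$ to $\nu(a) + \nu(b)$ and $x \mapsto \bar x$ to $0$ defines a homomorphism $N \to \Z/4$ which is non-trivial on $-1$. Thus $N$ is the pull-back of $\Z/4 \to \Z/2$ along the induced map $O(\bH) \to \Z/2$. This map is non-trivial on the image of $(t, 1)$, which is a transvection. All transvections in $O(\bH)$ are conjugate, and the reflection interchanging $e_1$ and $f_1$ reduces to one.
\end{proof}

For the rest of the section let $H = U^r$ with $r \geq 2$. We index a hyperbolic basis as $e_{\pm 1}, \dots, e_{\pm r}$, with $\phi(e_i, e_{-i}) = 1$. For $i \neq \pm j$ let $x_{ij} = x_{-j,-i}^{-1} \in G$ send $e_j$ to $e_j + e_i$ and $e_{-i}$ to $e_{-i} - e_{-j}$, and fix the other basis vectors. Let $G_0$ be the group generated by the $x_{ij}$. We use two standard facts about the Chevalley group of type $D_r$ over $\Z$.
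\begin{itemize}
\item The group $G_0 = {\rm Spin}_{r,r}(\Z)/\{\pm 1\}$ is the kernel of $G \to \pi_0 O_{r,r}(\mathbb{R}) = (\Z/2)^2$. In particular $G = G_0 \rtimes O(U)$.
\item For $r \geq 5$ the group $G_0$ is perfect and $H_2(G_0; \Z)$ has order four. Indeed the Steinberg group is centrally closed \cite{St} and is a central extension of ${\rm Spin}_{r,r}(\Z)$ by $\Z/2$ \cite{Ma, Be}.
\end{itemize}
Note that $\bH$ is self-dual and has no non-zero $G_0$-invariants or coinvariants.

\begin{Lemma} \label{h1}
If $r = 2$ or $r \geq 4$ then $H^1(G; \bH) = 0$.
\end{Lemma}

\begin{proof}
Let $s \colon G \to \bH$ satisfy $s(gg') = s(g) + gs(g')$. As $G_0$ is normal and has no invariants, it suffices to make $s$ vanish on $G_0$ by adding a coboundary. If $g$ and $g'$ commute then
\begin{equation} \label{comm}
(g' - 1)s(g) = (g - 1)s(g').
\end{equation}

For $r = 2$, identify $(H, q)$ with the integral $2 \times 2$ matrices and the determinant. Then $G_0$ is the image of $SL_2(\Z) \times SL_2(\Z)$, acting by left and right multiplication. Let $z \in SL_2(\Z)$ have order three. We may assume that $s$ vanishes on the group of order nine generated by $(z, 1)$ and $(1, z)$. Neither element fixes a non-zero vector of $\bH$, so by $(\ref{comm})$ the cocycle $s$ vanishes on both factors.

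Now let $r \geq 4$. The element $x_{ij}$ commutes with $x_{lm}$, $x_{lj}$ and $x_{il}$ whenever $l, m \notin \{\pm i, \pm j\}$. Also $x_{ij} - 1$ has image $\langle e_i, e_{-j} \rangle$. Applying $(\ref{comm})$ to these three kinds of elements shows that the coefficients of $e_m$, $e_j$ and $e_{-i}$ in $s(x_{ij})$ vanish. Using $x_{ij} = x_{-j,-i}^{-1}$ we may therefore write
\[ s(x_{ij}) = a_{ij}e_i + a_{-j,-i}e_{-j}. \]
For $|i|, |j|, |l|$ distinct, apply $s$ to the relation $x_{ij}x_{jl} = x_{il}x_{jl}x_{ij}$. The coefficient of $e_i$ gives $a_{ij} + a_{jl} = a_{il} + a_{ij}$. Hence $a_{il} =: a_l$ is independent of $i$, and $s(x_{ij}) = (x_{ij} - 1)\sum_l a_le_l$.
\end{proof}

Let $\Delta := O(U)^r \subset G$ be the block diagonal subgroup. The next result is what allows us to recognise the extension $(\ref{centext})$.

\begin{Proposition} \label{rigid}
Let $r \geq 5$ and let $X$ be an extension of $G$ by a finite sum $L$ of copies of the module $\bH$. Let $Y$ be a central extension of $X$ by a finite abelian group $\Theta$. If the preimage of $L$ in $Y$ is abelian and $\Delta$ lifts to $Y$, then $Y \to X$ splits.
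\end{Proposition}

\begin{proof}
The preimage $Y_L$ of $L$ is an extension of $G$-modules $0 \to \Theta \to Y_L \to L \to 0$. Doubling lifts defines a $G$-invariant homomorphism $L \to \Theta/2\Theta$, which vanishes because $L$ has no coinvariants. So $Y_L \to L$ splits as a map of abelian groups. The obstruction to an equivariant splitting lies in $H^1(G; \Hom(L, \Theta))$. This group vanishes by Lemma \ref{h1}, since $\Hom(L, \Theta)$ is a sum of copies of $\bH$. Thus $L$ lifts to a normal subgroup of $Y$. The quotient $Y'$ is a central extension of $G$ by $\Theta$ which splits over $\Delta$, and it suffices to split $Y'$.

In the real basis $e_i \pm e_{-i}$, the group $\Delta$ consists of the diagonal matrices in $O_r \times O_r$, and $\Delta \cap G_0$ consists of those in $SO_r \times SO_r$. The universal cover of the identity component of $O_{r,r}(\mathbb{R})$ gives a homomorphism
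\[ H_2(G_0; \Z) \lra \pi_1(SO_r \times SO_r) = (\Z/2)^2. \]
The matrices ${\rm diag}(-1, -1, 1, \dots, 1)$ and ${\rm diag}(1, -1, -1, 1, \dots, 1)$ have anticommuting lifts to ${\rm Spin}_r$. Placing this pair in either factor shows that $H_2(\Delta \cap G_0; \Z)$ maps onto $(\Z/2)^2$. As $H_2(G_0; \Z)$ has order four, $H_2(\Delta \cap G_0; \Z) \to H_2(G_0; \Z)$ is onto.

Since $G_0$ is perfect, the restriction of $Y'$ to $G_0$ is classified by a homomorphism $H_2(G_0; \Z) \to \Theta$, and we have just seen that this must vanish. The resulting splitting over $G_0$ is unique, so its image is normal in $Y'$. Together with the splitting over $O(U) \subset \Delta$ it splits $Y'$ over $G = G_0 \rtimes O(U)$.
\end{proof}

\section{Cohomotopy and $\Aut(M)$} \label{cohsec}

Let $k$ be even until further notice. We consider the group
\[ \Pi(M) := [\Sigma M, S^{k+1}] = [M, \Omega S^{k+1}], \]
on which $f \in \cE(M)$ acts by $x \mapsto x \circ \Sigma f^{-1}$. A related device, the group $[M, S^3]$, is used for $M = S^3 \times S^3$ by Pamuk \cite{P}.

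\begin{Lemma} \label{pilem}
The group $\Pi(M)$ is a central extension of $H$ by $A_k$ with commutator pairing $\phi(x, y)w$. The action on it is an isomorphism of extensions $\cE(M) \cong G(A_k, w)$.
\end{Lemma}

\begin{proof}
Since $\Sigma h \simeq 0$, the Puppe sequence gives an exact sequence of groups
\[ 0 \lra \pi_{2k+1}(S^{k+1}) \lra \Pi(M) \lra H^k(M) \lra 0. \]
Let $x, y \colon M \to \Omega S^{k+1}$ have images $\bar x, \bar y \in H^k(M)$. Their commutator factors as
\[ M \xrightarrow{\ x \wedge y\ } \Omega S^{k+1} \wedge \Omega S^{k+1} \lra \Omega S^{k+1}. \]
The middle space is $(2k-1)$-connected with a single bottom cell $S^{2k}$. So the first map is homotopic to a map of degree $\phi(\bar x, \bar y)$ onto this cell. On this cell the second map is the Samelson square, which is adjoint to $\pm w$. Hence the commutator is $\phi(\bar x, \bar y)w$, and in particular $A_k$ is central.

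An orientation preserving equivalence acts as the identity on $A_k$, so we obtain a map $\cE(M) \to G(A_k, w)$ over $G$. The pinch map with invariant $v \otimes \gamma \in H \otimes A_k$ changes $x$ by $\pm\phi(v, \bar x)\gamma$. The map on kernels is therefore an isomorphism.
\end{proof}

To treat diffeomorphisms we cut $\Pi(M)$ down using a framing $F$. Evaluation on the stable class $[M]_F$ is a homomorphism
\[ \varepsilon_F \colon \Pi(M) \lra \pi_k^s. \]
As $[M]_F$ has degree one, $\varepsilon_F$ restricts to stabilisation on $A_k$. By $(\ref{stab})$, its kernel $\wH_F$ is a central extension of $H$ by $\langle w \rangle$. For $k \neq 6$, Lemma \ref{pilem} shows that $\wH_F$ is a model for $\wH$, and we use this model to define $\wG$ and $\Cl(H)$.

Let $\Aut(M)_F$ be the stabiliser of $F$. The idea of analysing $\Aut(M)$ through its action on framings comes from \cite{Cr} and \cite{Kra}, and has its origin in \cite{Kry1}.

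\begin{Proposition} \label{framedprop}
The group $\Aut(M)$ acts transitively on framings. For $k \neq 6$ the action on $\wH_F$ is an isomorphism $\Aut(M)_F \cong \wG$. For all even $k$, the framing $F$ determines an isomorphism $\Aut(M) \cong \wG^{\cB}$, and these isomorphisms are compatible with connected sums.
\end{Proposition}

\begin{proof}
If $k = 6$ then $\Aut(M) = G$ and the framing is unique, so let $k \neq 6$. By $(\ref{stab})$ the subgroup $H \otimes S_k$ already acts transitively on framings, with stabiliser $H \otimes \langle \tau \rangle$. Thus $\Aut(M)_F$ is an extension of $G$ by $H \otimes \langle \tau \rangle$, and $\Aut(M)$ is its push-out along $H \otimes \langle \tau \rangle \subset H \otimes S_k$.

A diffeomorphism of $M^\bullet$ which preserves $F$ fixes $[M]_F$, and so preserves $\wH_F$. This gives a map $\Aut(M)_F \to \wG$ over $G$. On kernels it is ${\rm Id} \otimes J \colon H \otimes \langle \tau \rangle \to H \otimes \langle w \rangle$, so it is an isomorphism. Since $\tau$ is the sum of the basis $\cB$, the inclusion $H \otimes \langle \tau \rangle \subset H \otimes S_k$ is the diagonal map $\bH \to \bigoplus_{\cB} \bH$. The push-out of $\wG$ along the diagonal is $\wG^{\cB}$.

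Let $F'$ be a framing for a second manifold $M'$, and let $c$ and $c'$ be the collapse maps from $M \# M'$ to $M$ and $M'$. The induced map $c^* \colon \Pi(M) \to \Pi(M \# M')$ is the identity on $A_k$, and $c_*[M \# M']_{F \natural F'} = [M]_F$. The same holds for $c'$. Hence $\wH_{F \natural F'}$ is the central product of $\wH_F$ and $\wH_{F'}$. For $f \in \Gamma(M)$ we have $c \circ (f \# {\rm Id}) = f \circ c$ and $c' \circ (f \# {\rm Id}) = c'$. This proves compatibility on $\Aut(M)_F$, and on $H \otimes S_k$ it was noted in Section \ref{recall}.
\end{proof}

Parts (i) and (ii) of Theorem \ref{mainthm} are now proved.

\begin{proof}[Proof of Theorem \ref{splitthm} and Corollary \ref{actcor}]
A splitting of the upper row of $(\ref{ext})$ induces one of the lower row.

Let $k$ be even. If $k = 6$ then $\Aut(M) = G$. An indefinite even unimodular lattice of rank at most four is $U$ or $U^2$. In these cases $\wG \to G$ splits by Lemma \ref{lowrank}, and hence so does $\wG^{\cB} \to G$. An indefinite even unimodular lattice of rank at least six has a summand $U^3$ or $\pm E_8$. If $k \neq 6$ then $w \neq 0$, and Lemmas \ref{nonlift} and \ref{pilem} give a subgroup $(\Z/2)^4 \subset G$ which does not lift to $\cE(M)$.

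For odd $k$ we recall the known arguments. If $k \neq 3, 7$ then $S_k \to \pi_k(SO)$ is an isomorphism, so the stabiliser of a framing maps isomorphically to $G$. If $k = 3$ or $7$ then $M^\bullet \cong M_r^\bullet$ by \cite{Wa}. The extensions are then those of $M_r$, and \cite[Theorem 1.1]{Cr} applies.
\end{proof}

\section{The plumbing pairing and $\Gamma(M)$} \label{plumbsec}

Again let $k$ be even. Then $\sigma$ takes values of order at most two, so signs may be ignored. The role of the basis $\cB$ is explained by the next lemma.

\begin{Lemma} \label{orth}
The basis $\cB$ is orthogonal for $\sigma$. Consequently $\sum_{\beta \in \cB} \Sigma_\beta = \Sigma_\tau$.
\end{Lemma}

\begin{proof}
We must show that $\sigma(\beta, \beta + \tau) = 0$. By \cite{Wa}, the plumbing of $\beta$ and $\beta + \tau$ is determined by its intersection form $\lambda$ and its normal bundle function $n$, which satisfy
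\[ n(x + y) = n(x) + n(y) + \lambda(x, y)\tau. \]
If $e$ and $f$ are the classes of the two core spheres, then $n(e + f) = \beta + (\beta + \tau) + \tau = 0$. Using the basis $e, e + f$ we see that the manifold is also the plumbing of $\beta$ and $0$. Its boundary is therefore $\sigma(\beta, 0) = 0$.
\end{proof}

Let $F_1$ be the product of the standard stable framings of the two factors of $M_1 = S^k \times S^k$. It is the only framing which extends over both $S^k \times D^{k+1}$ and $D^{k+1} \times S^k$. Let $F_r$ be the framing of $M_r^\bullet$ given by the boundary connected sum of $r$ copies of $F_1$.

\begin{Lemma} \label{genusone}
The map $\Gamma(M_1) \to O(U)$ has a splitting which preserves $F_1$. For $k \neq 6$ the induced action of $O(U)$ on $\wH_{F_1}$ is that of Lemma \ref{lowrank} {\em (i)}.
\end{Lemma}

\begin{proof}
Let $\rho$ be a reflection of $S^k$. The maps $(x, y) \mapsto (y, x)$ and $\rho \times \rho$ are commuting involutions of $M_1$. They preserve orientation, the first because $k$ is even. They define a splitting of $\Gamma(M_1) = \pi_0\Diff(M_1) \to O(U)$, and they preserve $F_1$ by the characterisation above.

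Let $p_1, p_2 \in \Pi(M_1)$ be the suspensions of the two projections. The class $\varepsilon_{F_1}(p_i)$ is represented by a fibre $S^k$ with its bounding framing. So $p_1$ and $p_2$ lie in $\wH_{F_1}$, and they lift a hyperbolic basis. The first involution interchanges them. The second sends $p_i$ to $\Sigma\rho \circ p_i$. Now $\Sigma\rho$ is homotopic to the reversal of the suspension coordinate and $p_i$ is a suspension, so $\Sigma\rho \circ p_i = p_i^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} {\em (iii)}]
Choose a framing $F$ and put
\[ \Gamma'(M, F) := \big(\Theta_{2k+1} \times \Cl(H)^{\cB}\big) \big/ \langle (\Sigma_\beta, z_\beta) : \beta \in \cB \rangle. \]
By Proposition \ref{framedprop} this is a central extension of $\Aut(M)$ by $\Theta_{2k+1}$. Let $Y(M, F)$ be the Baer difference of $\Gamma(M)$ and $\Gamma'(M, F)$. We must show that $Y(M, F) \to \Aut(M)$ splits.

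\emph{Step 1: reduction to $M_r$.} Extension by the identity gives a map $\Gamma(M) \to \Gamma(M \# M')$, and $(\ref{tensor})$ gives a map $\Gamma'(M, F) \to \Gamma'(M \# M', F \natural F')$. Both are the identity on $\Theta_{2k+1}$. By Proposition \ref{framedprop} they cover the same map $\Aut(M) \to \Aut(M \# M')$. So $Y(M, F)$ is pulled back from $Y(M \# M', F \natural F')$.

Take $M' = (-M) \# M_5$. The manifold $M \# (-M)$ bounds $M^\bullet \times [0, 1]$. This is a parallelisable $(2k+1)$-dimensional handlebody with only $k$-handles attached to a disc, and hence a boundary connected sum of copies of $S^k \times D^{k+1}$. Therefore $M \# M' \cong M_r$ for some $r \geq 5$. As $\Aut(M_r)$ acts transitively on framings, we may choose the diffeomorphism to carry $F \natural F'$ to $F_r$. It remains to check the two hypotheses of Proposition \ref{rigid} for $Y(M_r, F_r)$, with $L = H \otimes S_k$.

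\emph{Step 2: commutators.} The group $L$ is generated by the elements $u \otimes \beta$, where $u$ belongs to the standard hyperbolic basis and $\beta \in \cB$. These are represented by Dehn twists. Consider two of them, $u \otimes \beta$ and $v \otimes \beta'$. If $\phi(u, v) = 0$, the twists may be chosen with disjoint supports. Otherwise they are twists about the two factors of one summand $S^k \times S^k$. Their commutator is then supported in the disc $D^k \times D^k$ where the supports meet, and there the twists have the form $(\ref{milnor})$. In both cases the commutator in $\Gamma(M_r)$ is $\phi(u, v)\sigma(\beta, \beta')$.

In $\Gamma'(M_r, F_r)$, the element $u \otimes \beta$ lifts to $\hat u$ in the copy of $E$ indexed by $\beta$. So the commutator there is $\phi(u, v)\Sigma_\beta$ if $\beta = \beta'$ and is zero otherwise. By Lemma \ref{orth} the two commutator pairings agree. Hence the preimage of $L$ in $Y(M_r, F_r)$ is abelian.

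\emph{Step 3: lifting $\Delta$.} Apply the splitting of Lemma \ref{genusone} in each summand of $M_r^\bullet = \natural_r M_1^\bullet$. The supports in different summands are disjoint, so this lifts $\Delta$ to $\Gamma(M_r)$. If $k = 6$ then $Y(M_r, F_r) = \Gamma(M_r)$ and we are done. If $k \neq 6$, the image of this lift in $\Aut(M_r)$ lies in $\Aut(M_r)_{F_r} = \wG$. By Lemma \ref{lowrank} (i) and $(\ref{tensor})$, this image lifts to $\Cl(H)$, and so diagonally to $\Cl(H)^{\cB}$. Thus one lift of $\Delta$ to $\Aut(M_r)$ lifts further to both $\Gamma(M_r)$ and $\Gamma'(M_r, F_r)$. It therefore lifts to their Baer difference.
\end{proof}

\begin{proof}[Proof of Corollary \ref{centcor}]
If every $\Sigma_\beta$ with $\beta \in \cB$ vanishes, then $(\ref{centext})$ splits by Theorem \ref{mainthm}. Otherwise the preimage of $H \otimes S_k$ in $\Gamma(M)$ is non-abelian, so $(\ref{centext})$ does not split. By Lemma \ref{orth} the first case forces $\Sigma_\tau = 0$, that is $k = 6, 14, 30$ or $62$. Conversely, for these $k$ we have $\cB \subset \{\tau\}$ and $\Sigma_\tau = 0$.
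\end{proof}

\begin{Remark}
For odd $k$, the argument of Step 1 still shows that $\Gamma(M)$ is the pull-back of $\Gamma(M_r)$ along a map $\Aut(M) \to \Aut(M_r)$. So Theorem \ref{mainthm}, together with \cite{Cr} and \cite{Kra}, determines $(\ref{centext})$ and $(\ref{ext})$ for every manifold covered by Kreck's theorem.
\end{Remark}

\section{Splitting $\pi_0\Diff(M_r) \to G$} \label{diffsec}

We first treat the Hopf invariant one dimensions. For $p = 3$ the following result, and the use of word maps to prove it, are due to Fried and Krylov \cite{F, Kry2}. Our observation is that words in two letters also make sense for octonions.

\begin{Proposition} \label{oct}
For $p = 3, 7$ the map $\pi_0\Diff(S^p \times S^p) \to SL_2(\Z)$ does not split.
\end{Proposition}

\begin{proof}
Regard $S^p$ as the unit quaternions or octonions. By Artin's theorem any two elements generate an associative subalgebra. So a point $(x, y) \in S^p \times S^p$ is the same thing as a multiplicative map from the free group $\langle a, b \rangle$ to $S^p$, with $a \mapsto x$ and $b \mapsto y$. Precomposition with inverse automorphisms defines a smooth action of $\Aut(\langle a, b \rangle)$ on $S^p \times S^p$. On $H$ it induces the inverse transpose of the action on the abelianisation.

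The braid group $B_3 = \langle t_1, t_2 \mid t_1t_2t_1 = t_2t_1t_2 \rangle$ is the mapping class group of the one-holed torus, and so acts on $\langle a, b \rangle$. The boundary twist $z = (t_1t_2)^6$ acts as conjugation by $[a, b]^{\pm 1}$, and $B_3/\langle z \rangle = SL_2(\Z)$. We obtain a homomorphism $\Phi \colon B_3 \to \Gamma(M_1)$ whose composite to $SL_2(\Z)$ is onto with kernel $\langle z \rangle$. Moreover $\Phi(z)^{\pm 1}$ is the commutator of
\[ (x, y) \longmapsto (x, x^{-1}yx) \quad \text{and} \quad (x, y) \longmapsto (y^{-1}xy, y). \]

Consider the map $S^p \to SO_p$ sending $x$ to $y \mapsto x^{-1}yx$. It is the product of the maps $S^p \to SO_{p+1}$ given by $y \mapsto x^{-1}y$ and $y \mapsto yx$. These two are conjugate under $y \mapsto \bar y$, so they represent the same generator of $\pi_p(SO)$. Now $S_p \cong \Z$ has index two in $\pi_p(SO)$, so our map represents a generator $\gamma$ of $S_p$. Deforming it to be the identity outside the hemisphere centred at $-1$, we obtain from $(\ref{milnor})$ that $\Phi(z) = \pm\sigma(\gamma, \gamma)$. This sphere, called $\Sigma_Q$ in \cite{Kra}, generates $bP_{2p+2}$. The latter is a direct summand of $\Theta_{2p+1}$ of even order; see \cite{Kra, Bru}. Hence
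\[ \Phi(z) \in \Theta_{2p+1} \setminus 2\Theta_{2p+1}. \]

In particular $\Phi$ induces a splitting of $\Aut(M_1) \to SL_2(\Z)$. All such splittings are conjugate, because $H^1(SL_2(\Z); \Z^2) = 0$. Indeed, by $(\ref{comm})$ a cocycle $s$ satisfies $2s(g) = (1 - g)s(-1)$. So $s(-1)$ is invariant mod $2$, hence divisible by $2$, and $s$ is the coboundary of $-s(-1)/2$.

If $\Gamma(M_1) \to SL_2(\Z)$ had a splitting, a conjugate of it would therefore differ from $\Phi$ by a homomorphism $\theta \colon B_3 \to \Theta_{2p+1}$. This would give $\Phi(z) = \theta(z) = 6\,\theta(t_1t_2) \in 2\Theta_{2p+1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diffthm}]
For odd $k$, Krannich \cite[Corollary C]{Kra} shows that there is no splitting if $r \geq 2$, and that there is one if $r = 1$ and $k \neq 3, 7$. Proposition \ref{oct} covers the remaining cases.

Let $k$ be even. There is a splitting for $r = 1$ by Lemma \ref{genusone}, and for $k = 6$ by Theorem \ref{mainthm}. For $k \neq 6$ and $r \geq 3$ there is none by Theorem \ref{splitthm}.

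Finally let $k \neq 6$ and $r = 2$. By Lemma \ref{h1}, every splitting of $\Aut(M_2) = \wG^{\cB} \to G$ is conjugate to the diagonal splitting given by $\zeta$ from Lemma \ref{lowrank} (ii). Let $\xi \in H^2(\Z/2; \Z/2)$ be the class of $\Z/4$. By Theorem \ref{mainthm} and Lemma \ref{orth}, the obstruction to lifting the diagonal splitting to $\Gamma(M_2)$ is
\[ \sum_{\beta \in \cB} \delta^*\xi \cdot \Sigma_\beta = \delta^*(\xi \cdot \Sigma_\tau) \in H^2(G; \Theta_{2k+1}). \]
The map $\delta^*$ is injective, because $\delta$ is split by a reflection. The class $\xi \cdot \Sigma_\tau$ is the image of $\Sigma_\tau$ in $H^2(\Z/2; \Theta_{2k+1}) = \Theta_{2k+1}/2\Theta_{2k+1}$. So the obstruction vanishes exactly when the Kervaire sphere is divisible by $2$.
\end{proof}

\end{document}
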